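\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\proof}{\noindent{\bf Proof}\par}
\newcommand{\done}[1]{\begin{flushright}\fbox{#1}\end{flushright}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{Infinite bumping of deformation spaces of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed orientable surface of genus at least two. We find a representation of $\pi_1(S)$ in $PSL_3(\C)$, on the boundary of quasi-Hitchin space, that lies in the closures of infinitely many components of the space of Anosov representations. Hence these components do not form a locally finite family. We also show that quasi-Hitchin space in $PSL_d(\C)$ self-bumps for every $d\geq 3$.
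\end{abstract}

\section{Introduction}

This paper concerns the way in which the components of a space of Anosov representations fit together. Let $S$ be a closed orientable surface of genus $g\geq2$, let $\Gamma=\pi_1(S)$, and let $\cA(S)\subset Hom(\Gamma,PSL_3(\C))$ be the open set of Anosov representations \cite{La,GW2}. One of its components contains the quasifuchsian representations, composed with the irreducible representation $\iota:PSL_2(\C)\to PSL_3(\C)$. This is {\em quasi-Hitchin space}, studied by Dumas and Sanders in \cite{DS}. Other Anosov representations come from the work of Barbot \cite{Ba} and from complex hyperbolic disc bundles \cite{AGG}.

Two components {\em bump} at a representation that lies in both of their closures. Anderson and Canary \cite{AC} discovered bumping for Kleinian groups, and Holt \cite{Ho} showed that any finite number of components can bump at one point. Still, the convex cocompact representations in $PSL_2(\C)$ of a fixed one-ended, torsion free hyperbolic group form only finitely many components \cite{CM}, and those of $\Gamma$ form just one. In carrying this theory to higher rank (see \cite{Ca} for a survey of that program) two questions come first. Does quasi-Hitchin space bump other components? Does finiteness survive at least locally, so that a compact set of representations meets only finitely many components? We answer both.

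\medskip\noindent
{\bf Theorem \ref{main}} {\em There is a representation $\rho_\infty$ in the boundary of quasi-Hitchin space that lies in the closures of infinitely many distinct components of $\cA(S)$. It is the composition of $\iota$ with a representation in the boundary of quasifuchsian space.}
\medskip

To our knowledge, not even two components of $\cA(S)$ were known to bump. In Theorem \ref{self} we show that the same Kleinian group is a point of self-bumping for quasi-Hitchin space in $PSL_d(\C)$, for every $d\geq3$. For $d=2$ self-bumping is due to McMullen \cite{Mc}. Our proof of Theorem \ref{main} is special to $d=3$.

We outline the argument. It is built on the idea of Bromberg and Holt \cite{BH}, which in turn uses the wrapping construction of \cite{AC}. A cusp can be opened in such a way that the surface wraps around the new short geodesic, and the number of wraps cannot change along a path that stays near the cusped group. Seen from the cusp, the limit curve consists of two nearly horizontal arcs, at heights $0$ and $h$. When the cusp is opened by Dehn filling, the complex one-parameter group through the short curve acquires a period $\Omega$. The wraps correspond to the multiples of $\Omega$ that are caught at heights between $0$ and $h$.

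In $PSL_3(\C)$ the role of the periods is taken by the zeros of a matrix coefficient $F(t)$ of the one-parameter group. These zeros need not form an arithmetic progression through $0$. For each $n$ we arrange that the first $n-1$ zeros in a row pass below the arcs and that only the $n$-th is caught. This takes no more room than a single wrap, so one value of $h$, and hence one limit $\rho_\infty$, serves for every $n$.

It remains to tell the resulting representations apart, and here we depart from \cite{BH}. Their invariant is local, and the representations it separates lie in one component. We need an invariant of components. We use the triples of points on the limit curve that are collinear in $\C P^2$. They form a one-cycle in the unit tangent bundle of $S$, dual to a characteristic class of the kind introduced by Guichard and Wienhard \cite{GW1}. At a collinear triple the triple ratio equals $-1$, so the cycle splits according to the value of the logarithm of the triple ratio. The homology class of each part is an invariant, and in our examples one of these classes grows linearly with $n$.

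To see that the examples are Anosov we prove a gluing lemma. It is a relative of the Klein-Maskit combination theorem, of its Anosov version \cite{DK}, and of Weisman's filling theorem \cite{We}. We give a direct proof because we need estimates on the limit curve that are uniform in $n$ and $h$.

\section{Preliminaries}

Let $G=PSL_3(\C)=PGL_3(\C)$. A {\em flag} is a pair $(p,\ell)$ of a nonzero column vector and a nonzero row vector, each up to scale, with $\ell p=0$. Two flags are {\em transverse} if $\ell_1p_2\neq0$ and $\ell_2p_1\neq0$. Three pairwise transverse flags have a $G$-invariant {\em triple ratio}
$$T=\frac{(\ell_1p_2)(\ell_2p_3)(\ell_3p_1)}{(\ell_2p_1)(\ell_3p_2)(\ell_1p_3)}\in\C^*.$$
The determinant $\delta=\det(p_1,p_2,p_3)$ is an invariant section of a $G$-equivariant complex line bundle on the space of triples. The determinant of the matrix $(\ell_ip_j)$ is the sum of the numerator and the denominator of $T$. This gives the classical implication
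\begin{equation}\label{collinear}
\delta=0\quad\Longrightarrow\quad T=-1.
\end{equation}

For $\alpha,\beta\in\C$ let
$$X(\alpha,\beta)=\begin{pmatrix}0&1&0\\0&0&1\\0&\alpha\beta&\alpha-\beta\end{pmatrix},\qquad N=X(0,0).$$
The eigenvalues of $X(\alpha,\beta)$ are $\alpha,0,-\beta$. We normalize $\iota$ so that it sends $z\mapsto z+t$ to $e^{tN}$ and $z\mapsto kz$ to ${\rm diag}(k,1,k^{-1})$. The $\iota$-equivariant Veronese curve $\nu(z)=(p_z,\ell_z)$ is given by $p_z=(z^2/2,z,1)^t$, $\ell_z=(1,-z,z^2/2)$ and $\nu(\infty)=(e_1,e_3^t)$. Since $\ell_zp_{z'}=(z'-z)^2/2$, any three distinct Veronese flags have $T=1$.

We embed $G$ in the product of two copies of the projective space of $3\times3$ matrices by $A\mapsto([A],[A^{-1}])$, and we fix a Riemannian distance on this product. Left and right multiplication by $G$ extend continuously to it. For $z,z'\in\C P^1$ put $\langle z,z'\rangle=([p_z\ell_{z'}],[p_{z'}\ell_z])$. Then
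\begin{equation}\label{equiv}
\iota(a)\langle z,z'\rangle\iota(a')^{-1}=\langle az,a'z'\rangle .
\end{equation}
As $|t|\to\infty$, $e^{tN}$ tends to $\Pi=\langle\infty,\infty\rangle=([N^2],[N^2])$. As $k\to\infty$, ${\rm diag}(k,1,k^{-1})$ tends to $\langle\infty,0\rangle=([e_1e_1^t],[e_3e_3^t])$.

Write $\sigma_1\geq\sigma_2\geq\sigma_3$ for singular values. By \cite{KLP,BPS}, a representation $\rho:\Gamma\to G$ is {\em Anosov} if and only if there are $C,\mu>0$ with $(\sigma_2/\sigma_1)(\rho(\gamma))\leq Ce^{-\mu|\gamma|}$ for all $\gamma$, where $|\gamma|$ is word length. We will use the following standard facts.

\begin{theorem}[\cite{La,GW2,BPS}]\label{anosov}
The set $\cA(S)$ is open. Each $\rho\in\cA(S)$ has a continuous equivariant limit map $\xi=(p,\ell)$ from the circle $\partial\Gamma$ to flags, which takes distinct points to transverse flags and depends continuously on $\rho$. If $\gamma_j\to x\in\partial\Gamma$, then every limit of $[\rho(\gamma_j)]$ has column space spanned by $p(x)$, and every limit of $[\rho(\gamma_j)^{-1}]$ has row space spanned by $\ell(x)$.
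\end{theorem}

The same holds for Borel Anosov representations in $PSL_d(\C)$, which are defined by asking for exponential gaps between all consecutive singular values. If $\iota\circ\bar\rho$ is Anosov then $\bar\rho$ is convex cocompact, and so quasifuchsian.

We also need a simple form of the usual cone argument.

\begin{lemma}\label{cone}
Suppose that $\|A_j-e_1e_1^t\|\leq\theta\leq1/10$ for $1\leq j\leq l$, and let $A=A_1\cdots A_l$. Then $A$ maps the cone $\|(x_2,x_3)\|\leq|x_1|$ into the cone $\|(x_2,x_3)\|\leq2\theta|x_1|$, and
$$\sigma_2(A)/\sigma_1(A)\leq\prod_j2\sigma_2(A_j),$$
where each factor is at most $1/5$.
\end{lemma}

\proof
Each $A_j$ maps the first cone into the second, and multiplies $|x_1|$ there by at least $4/5$. Hence $\sigma_1(A)\geq(4/5)^l$. Passing to second exterior powers gives $\sigma_1(A)\sigma_2(A)\leq\prod\frac{11}{10}\sigma_2(A_j)$. Divide by $\sigma_1(A)^2$ and note that $\sigma_2(A_j)\leq\theta$.
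\done{proof of Lemma \ref{cone}}

\section{Wraps and collinear triples}\label{wraps}

Orient $\partial\Gamma$. The quotient $Y$ of the space of positively ordered triples in $\partial\Gamma$ by $\Gamma$ is a closed oriented 3-manifold, the unit tangent bundle of $S$. For $\rho\in\cA(S)$ the limit map gives a function $T:Y\to\C^*$ and a section $\delta$ of a complex line bundle over $Y$.

Suppose that $T$ has a continuous logarithm on $Y$, and choose one. By (\ref{collinear}) the compact set
$$Z=\{\delta=0,\ \log T=-\pi i\}$$
is open in the zero set of $\delta$. If we perturb $\delta$ to a smooth transverse section, its zeros near $Z$ form an oriented link. The homology class of the link is independent of the perturbation, and we project it to $H_1(S;\Z)$. Let $\cE(\rho)\subset H_1(S;\Z)$ be the set of classes obtained from all choices of the logarithm.

\begin{lemma}\label{invariant}
The set $\cE(\rho)$ is finite. If it is defined at one point of a component of $\cA(S)$, then it is defined and constant on that component.
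\end{lemma}

\proof
As $Y$ is compact, $Z$ is empty for all but finitely many choices of logarithm. Components of $\cA(S)$ are path connected, being open subsets of an algebraic set. Along a path, $T$, $\delta$ and the line bundle extend continuously over $[0,1]\times Y$ by Theorem \ref{anosov}, and so does any logarithm of $T$. The set $\{\delta=0,\ \log T=-\pi i\}$ is again compact and open in the zero set. After a perturbation it gives a homology between the links at the two ends.
\done{proof of Lemma \ref{invariant}}

We now describe a model for the limit curve near a short curve. Let $\re\alpha>0$ and $\re\beta>0$, let $X=X(\alpha,\beta)$, and let $F(t)$ be the $(1,3)$ entry of $e^{tX}$. The third column of $e^{tX}$ is $(F,F',F'')^t$, and
$$F=\frac{\Phi}{\alpha+\beta},\qquad\Phi(t)=\frac{e^{\alpha t}-1}{\alpha}+\frac{e^{-\beta t}-1}{\beta}.$$
The function $F$ has a double zero at $0$. For $h>0$ we call $(\alpha,\beta,h)$ {\em admissible} if $F$ has no other zero on the three lines $\R$ and $\R\pm ih$.

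Let $\mathbb S$ be the circle $\R\cup(\R+ih)\cup\{\pm\infty\}$, oriented so that $\R$ runs from left to right. Put $\zeta(z)=e^{zX}\nu(0)$, and let $\zeta(\pm\infty)$ be the attracting and repelling flags of $e^X$. Pairing the row vector of $\zeta(z)$ with the column vector of $\zeta(z')$ gives $F(z'-z)$, and the coefficients of $e^{\alpha t}$ and $e^{-\beta t}$ in $F$ are nonzero. So in the admissible case $\zeta$ is continuous on $\mathbb S$ and takes distinct points to transverse flags. Set $\vartheta(t)=F(t)/F(-t)$, so that $\vartheta(0)=1$. Then
\begin{equation}\label{modelT}
T(z_1,z_2,z_3)=\frac{\vartheta(z_2-z_1)\,\vartheta(z_3-z_2)}{\vartheta(z_3-z_1)}.
\end{equation}
The function $\vartheta'/\vartheta$ tends to $\alpha-\beta$ at both ends of each of the three lines. Let $K<\infty$ be the supremum of its modulus on these lines.

\begin{lemma}\label{wrap}
Let $(\alpha,\beta,h)$ be admissible. On the positive triples of $\mathbb S$ there is a continuous branch $\log T$, invariant under cyclic permutations and real translations, and there is an integer $w$, with the following properties.
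\begin{enumerate}
\item If a triple contains two points $z,z'$ of $\R$, then $|\log T|\leq2K|z-z'|$.
\item If it contains two points $z,z'$ of $\R+ih$, then $|\log T-2\pi iw|\leq2K|z-z'|$.
\item Suppose that the only zeros of $F$ with $|\im t|\leq h$ are $0$ and a simple zero $t_*$ with $\re t_*<0<\im t_*$. Then $w=1$.
\end{enumerate}
\end{lemma}

We call $w$ the {\em wrapping number}.

\medskip
\proof
Choose continuous vector representatives $p,\ell$ of $\zeta$. On the annulus of distinct pairs, the function $\ell(z)p(z')/\ell(z')p(z)$ is inverted by the exchange of $z$ and $z'$. The exchange is homotopic to the identity, so the function has a logarithm. Summing over the three cyclic pairs gives a cyclically invariant logarithm of $T$. It is invariant under the translation flow because $T$ is.

The positive triples with $z_1<z_2$ in $\R$ form a connected set. On it, by (\ref{modelT}), integrating $\vartheta'/\vartheta$ along two horizontal segments of length $z_2-z_1$ gives a continuous logarithm of $T$ bounded by $2K(z_2-z_1)$. We normalize $\log T$ to agree with it, which gives (1). The same argument on $\R+ih$ gives (2).

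For (3), follow the triple $(0,z,ih)$ as $z$ runs from $0$ to $+\infty$ along $\R$ and returns to $ih$ along $\R+ih$. Then $\log T$ changes by $2\pi iw$, and $T=\vartheta(z)/(\vartheta(z-ih)\vartheta(ih))$. Since $\vartheta(-t)=1/\vartheta(t)$, closing the path by the segment from $ih$ to $0$ adds nothing to the change. By the argument principle $w=n_+-n_-$, where $n_\pm$ is the number of zeros minus the number of poles of $\vartheta$ in $\{\re t>0,\ 0<\pm\im t<h\}$. The only contribution is the pole at $-t_*$, so $n_+=0$ and $n_-=-1$.
\done{proof of Lemma \ref{wrap}}

Real translations act freely and properly on the positive triples of $\mathbb S$, with quotient an oriented surface $D$. By translating the middle point to the imaginary axis, one sees that a sequence can leave every compact subset of $D$ only if the distance between two points on the same line tends to $0$. In that case $T\to1$, so the zero set of $\delta$ in $D$ is compact. The {\em degree} of $(\alpha,\beta,h)$ is the algebraic number of zeros of $\delta$ in $D$ at which $\log T=-\pi i$.

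A diagonal matrix conjugates $\epsilon X(\alpha,\beta)$ to $X(\epsilon\alpha,\epsilon\beta)$, and diagonal matrices fix $\nu(0)$. Hence for $\epsilon>0$,
\begin{equation}\label{scale}
(\epsilon\alpha,\epsilon\beta,h)\ \mbox{ and }\ (\alpha,\beta,\epsilon h)
\end{equation}
are admissible together, and have the same wrapping number and degree.

We next produce models of wrapping number one and large degree. For the rest of this section fix an integer $n\geq1$, and put
$$\kappa=1+i,\qquad\alpha=1/\kappa,\qquad\beta=2\pi i/\Omega,\qquad\Omega=-m+iy,$$
with $m$ large and $y$ near $1/n$. Then $\re\beta=2\pi y/|\Omega|^2>0$.

\begin{lemma}\label{zeros}
For all large $m$ there is a continuous function $y=y(h)$, defined on an interval $0\leq h\leq h_0$ independent of $m$, such that the only zeros of $F$ with $|\im t|\leq h_0$ are $0$ and one simple zero $t_*$, and $\im t_*=h/2$. As $m\to\infty$ and $h\to0$ we have $y\to1/n$ and $t_*=n\Omega-\kappa+o(1)$. In particular, for $0<h\leq h_0$ the triple $(\alpha,\beta,h)$ is admissible and has wrapping number $1$.
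\end{lemma}

\proof
Consider zeros $t$ of $\Phi$ along a sequence with $m\to\infty$, $y\to1/n$ and $\im t\to0$. We cannot have $\re t\to+\infty$, since the first term of $\Phi$ would grow exponentially while the second is $O(|t|)$.

On bounded sets $\Phi$ converges to $\Phi_0(t)=\kappa(e^{\alpha t}-1-\alpha t)$. For real $t=2x\neq0$,
$$|e^{\alpha t}|^2=e^{2x}\neq1+2x+2x^2=|1+\alpha t|^2 .$$
So the only real zero of $\Phi_0$ is the double zero at $0$. By Hurwitz's theorem, a bounded sequence of our zeros is eventually $0$.

If $\re t\to-\infty$ then $e^{-\beta t}=1+\beta(\kappa+o(1))$, so $t=j\Omega-\kappa+o(1)$ with $j\in\Z$. Since $\im t=jy-1+o(1)$, we get $j=n$.

Conversely, $\Phi(n\Omega+\tau)\to-\kappa-\tau$, uniformly for bounded $\tau$ and $y$. So there is a single simple zero $t_*=n\Omega-\kappa+o(1)$. It is holomorphic in $\Omega$, and $dt_*/d\Omega\to n$ by Cauchy's estimate. Thus $\im t_*=ny-1+o(1)$ is strictly increasing in $y$, and we can solve $\im t_*=h/2$. The last statement follows from Lemma \ref{wrap}.
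\done{proof of Lemma \ref{zeros}}

\begin{lemma}\label{degree}
For $m$ large and $h>0$ small, the degree of the model in Lemma \ref{zeros} differs from $\pm3(n-1)$ by at most $48$.
\end{lemma}

\proof
All limits are taken as $m\to\infty$ and $h\to0$. Label the points of a triple so that $\re z_1\leq\re z_2\leq\re z_3$, and put $u=z_2-z_1$ and $v=z_3-z_2$. There are eight ways to assign the points to the two lines. For each of them, $\re u$ and $\re v$ are coordinates modulo translation, while $\im u$ and $\im v$ are constants in $\{0,\pm h\}$. An unordered triple gives three points of $D$. They have the same value of $\log T$ and the same index, because cyclic permutation preserves $\delta$ and the orientation.

\medskip\noindent{\em Locating the zeros.}
In a suitable eigenbasis the column vector of $\zeta(z)$ is $(e^{\alpha z},1,e^{-\beta z})^t$. A triple containing both of $\pm\infty$ is not collinear. A collinear triple containing one of them would have $e^{\beta u}=1$ or $e^{\alpha v}=1$, which is impossible for small $h$. For finite triples, $\delta$ is a nowhere vanishing multiple of
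\begin{equation}\label{delta}
\frac{e^{\beta u}-1}{\beta}-(1-e^{-\alpha u})\,\frac{1-e^{-\beta v}}{\beta(e^{\alpha v}-1)}.
\end{equation}
On the half-strip $\re v\geq-1$, $|\im v|\leq1$, the last fraction converges uniformly to
$$\psi(v)=\frac{v}{e^{\alpha v}-1}=\kappa-\frac v2+\frac{\alpha v^2}{12}+\cdots,$$
which tends to $0$ at infinity. For $v=2x>0$ we have $|e^{\alpha v}-1|^2=2e^x(\cosh x-\cos x)$ and $\cosh x-\cos x\geq x^2$. Therefore
\begin{equation}\label{psi}
|\alpha\psi(v)|<1,\qquad\im\psi(v)=\frac{x\sin x}{\cosh x-\cos x}<1=\im\psi(0).
\end{equation}

Suppose that $u$ stays bounded along a sequence of zeros. Dividing (\ref{delta}) by $u$ and passing to a limit gives
$$1=\alpha\psi(v)\int_0^1e^{-\alpha us}\,ds,\qquad u\in[0,\infty),\ v\in[0,\infty].$$
By (\ref{psi}) this forces $u=v=0$. Then $T\to1$ by (\ref{modelT}), contrary to (\ref{collinear}).

Hence $\re u\to\infty$, and (\ref{delta}) gives $u=-j\Omega+U$, with $j\geq1$ an integer and $U=\psi(v)+o(1)$. Taking imaginary parts, $\im\psi(v)=jy+o(1)$. By (\ref{psi}) we have $j\leq n$, and $v\to0$ exactly when $j=n$. Also $\re v<V$, where $V$ is chosen so that $|\psi|<1/(2n)$ on $[V,\infty)$.

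\medskip\noindent{\em Counting them.}
Fix $j$ and an assignment to the lines. As a function of $(U,v)$, the expression (\ref{delta}) converges locally uniformly to $U-\psi(v)$. So for bounded $U$ and for $v$ near $[0,V]$ it is a nowhere vanishing multiple of $U-\psi_j(v)$, where $\psi_j$ is holomorphic and $\psi_j\to\psi$. The real part of the equation $U=\psi_j(v)$ determines $\re U$. The zeros and their indices are therefore read off from the function
$$\re v\ \longmapsto\ \im U-\im\psi_j(v),$$
in which $\im U=j/n+o(1)$ is constant.

If $j<n$, this function is negative at $0$ and positive at $V$. The total index is then $\pm1$, with a sign that does not depend on $j$. If $j=n$,  all zeros lie near $0$, where the function is strictly convex because $\im\alpha<0$. There are then at most two zeros, each of index $0$ or $\pm1$. So $j=n$ contributes at most $2\cdot8\cdot3=48$ to the degree in absolute value.

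\medskip\noindent{\em The value of $\log T$.}
By Lemma \ref{zeros}, $\vartheta$ has no zeros or poles in the rectangle $|\re t|\leq(n-\frac12)m$, $|\im t|\leq h$. Take the branch of $\log\vartheta$ there that vanishes at $0$, which is an odd function, and put
$$\Lambda=\log\vartheta(u)+\log\vartheta(v)-\log\vartheta(u+v).$$
The triple $(z_1,z_2,z_3)$ is positive if $z_2\in\R$ and negative otherwise. For a fixed assignment, on the connected region $\re(u+v)<(n-\frac12)m$, the positively ordered triple thus has
$$\log T=c+\Lambda\ \ \mbox{ if }z_2\in\R,\qquad\log T=c-\Lambda\ \ \mbox{ if }z_2\in\R+ih,$$
for a constant $c$. Let $\re u$ and $\re v$ tend to $0$. Then $\Lambda\to0$, and Lemma \ref{wrap} shows that $c=0$ if at least two of the points lie on $\R$, and $c=2\pi i$ otherwise.

The zeros with $j<n$ lie in this region, and we claim that $\Lambda=\pi i$ at each of them. At $t=-j\Omega+\tau$ we have $\Phi'(t)/\Phi(t)\to\alpha$ and $\Phi(-t)\to\tau-\kappa$, so $\vartheta'/\vartheta\to\alpha-1/(\tau-\kappa)$. Along a convergent sequence of zeros, $\Lambda$ therefore tends to
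$$\Lambda_0(v)=\log\frac{\Phi_0(v)}{\Phi_0(-v)}-\alpha v+\Log(\psi(v)+v-\kappa)-\Log(\psi(v)-\kappa)$$
for some $v>0$. The first logarithm vanishes at $v=0$. The other two are principal values, and by (\ref{psi}) their arguments lie in the lower half-plane. So $\Lambda_0$ is continuous on $(0,\infty)$. The identity
$$\frac{\psi(v)+v-\kappa}{\psi(v)-\kappa}=-e^{\alpha v}\,\frac{\Phi_0(-v)}{\Phi_0(v)}$$
gives $e^{\Lambda_0}=-1$, so $\Lambda_0$ is constant. As $v\to0$ the two arguments are asymptotic to $v/2$ and $-v/2$, so the constant is $\pi i$. At a zero of $\delta$, $\Lambda$ is an odd multiple of $\pi i$, and the claim follows.

Consequently a zero with $j<n$ has $\log T=-\pi i$ for just one assignment, namely $z_1,z_3\in\R$ and $z_2\in\R+ih$. These zeros contribute $\pm3(n-1)$.
\done{proof of Lemma \ref{degree}}

\section{Bumping}

We now build the models of \S\ref{wraps} into representations of $\Gamma$. Write $S$ as the double of a planar surface $\Sigma$ with $r=g+1$ boundary curves. Let $\Sigma_1,\Sigma_2$ be the two halves and $c_1,\dots,c_r$ the curves between them. Each $c_k$ is nonseparating. Realize
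$$\Delta=\pi_1(\Sigma)=\langle\gamma_1,\dots,\gamma_r\mid\gamma_1\cdots\gamma_r\rangle$$
as a Fuchsian group of finite covolume, and choose $b_k\in PSL_2(\R)$ so that $b_k^{-1}\gamma_kb_k$ is $z\mapsto z+1$. Let $\mu_k$ be a path across $c_k$, from the base point of $\Sigma_1$ to that of $\Sigma_2$, which conjugates one copy of $\gamma_k$ to the other. Every element of $\Gamma$ has a reduced expression
\begin{equation}\label{word}
a_0\,\mu_{k_1}\,a_1\,\mu_{k_2}^{-1}\,a_2\cdots\mu_{k_l}^{-1}\,a_l,\qquad a_j\in\Delta,
\end{equation}
in which $a_j\notin\langle\gamma_k\rangle$ whenever $k_j=k_{j+1}=k$.

Suppose we are given $h>0$, matrices $X_k=X(\alpha_k,\beta_k)$, and elements $B_k\in G$ with
\begin{equation}\label{relation}
B_1e^{X_1}B_1^{-1}\cdots B_re^{X_r}B_r^{-1}=1 .
\end{equation}
Set $\rho(\gamma_k)=B_ke^{X_k}B_k^{-1}$ and $\rho(\mu_k)=B_ke^{ihX_k}B_k^{-1}$. These commute, so substitution in (\ref{word}) defines a representation $\rho:\Gamma\to G$. The choice $X_k=N$, $B_k=\iota(b_k)$ gives a representation $\rho_\infty=\iota\circ\bar\rho_\infty$ that depends only on $h$.

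\begin{lemma}\label{deform}
For $X_1,\dots,X_r$ near $N$, equation (\ref{relation}) has a continuously varying solution with $B_k=\iota(b_k)$ when all $X_k=N$. If all $\alpha_k$ and $\beta_k$ equal one number $\beta\to0$, there are also solutions $B_k\to\iota(b_k)$ for which $\rho$ takes values in $\iota(PSL_2(\C))$.
\end{lemma}

\proof
At the given solution, the derivative of the left side of (\ref{relation}) with respect to the $B_k$ has image
$$\sum_kAd\,\iota(\gamma_1\cdots\gamma_{k-1})\,\big(1-Ad\,\iota(\gamma_k)\big)\,\mathfrak{sl}_3(\C).$$
A vector Killing-orthogonal to this is fixed by $\iota(\gamma_1)$, then by $\iota(\gamma_2)$, and so on. It is zero because $\iota(\Delta)$ is irreducible. The implicit function theorem gives the first statement.

The same argument solves (\ref{relation}) in $PSL_2(\C)$, with each $X_k$ replaced by an element of $\mathfrak{sl}_2(\C)$ that has eigenvalues $\pm\beta/2$ and is near the generator of $z\mapsto z+t$. Its image $X'$ under $\iota$ is conjugated to $X(\beta,\beta)$ by the matrix with rows $e_1^t$, $e_1^tX'$, $e_1^tX'^2$. This matrix is near the identity, and we absorb it in the $B_k$.
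\done{proof of Lemma \ref{deform}}

From now on the $\alpha_k$ and $\beta_k$ have positive real parts. Let $\eta$ be the maximum over $k$ of the four numbers
\begin{equation}\label{eta}
\|X_k-N\|,\quad\dist(B_k,\iota(b_k)),\quad\sup_{t\in\R}\dist(e^{tX_k},e^{tN}),\quad\sup_{t\in\R}\dist(e^{(t\pm ih)X_k},\Pi).
\end{equation}
In the next two lemmas, $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in all the data, including $h$.

The lifts of the $c_k$, which we call {\em walls}, cut the universal cover of $S$ into {\em pieces}. For a piece $P$, collapsing the closed arc behind each wall of $P$ gives a monotone map $q_P$ from $\partial\Gamma$ to the circle at infinity of the Fuchsian group of $P$. For the base piece this is a $\Delta$-equivariant map $q:\partial\Gamma\to\R P^1$, and we orient $\partial\Gamma$ so that $q$ preserves orientation.

For a given $k$, the endpoints $\gamma_k^\pm$ of the wall fixed by $\gamma_k$ divide $\partial\Gamma$ into open arcs $I_1$ and $I_2$, with $I_1$ on the side of the base piece. Let $q_1=b_k^{-1}q$, and let $q_2$ be the corresponding map for the piece across the wall. Then $q_j$ is finite exactly on $I_j$, and $q_j(\gamma_kx)=q_j(x)+1$.

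\begin{lemma}\label{glue}
If $\eta$ is small enough then $\rho$ is Anosov. For each $k$, and uniformly in $x\in\partial\Gamma$, the flag $B_k^{-1}\xi(x)$ is within $o(1)$ of $\nu(q_1(x))$, and $e^{-ihX_k}B_k^{-1}\xi(x)$ is within $o(1)$ of $\nu(q_2(x))$.
\end{lemma}

\proof
Remove from $\mathbb H^2$ a $\Delta$-invariant family of disjoint open horoballs at the cusps. Call the rest $H_0$ and fix $o\in H_0$. We identify unit tangent vectors with elements $f\in PSL_2(\R)$, so that $f$ points from $f(0)$ to $f(\infty)$ and the geodesic flow is right multiplication by $\phi_t(z)=e^tz$. Each $f$ based in $H_0$ can be written $f=a\omega$, with $a\in\Delta$ and $\omega$ in a fixed compact set, and we put $\tilde f=\rho(a)\iota(\omega)$. Fix a small $\theta>0$, and choose $L$ so that $\iota(\phi_t)$ is within $\theta$ of $\langle\infty,0\rangle$ for $t\geq L$.

Let $\gamma$ be given by (\ref{word}). To the letter $a_j$ we attach the geodesic from the cusp $b_{k_j}(\infty)$ to the cusp $a_jb_{k_{j+1}}(\infty)$. These cusps are distinct because the word is reduced. For $j=0$ the geodesic starts at $o$ instead, and for $j=l$ it ends at $a_lo$. On each geodesic mark the first tangent vector based in $H_0$. Then, for as long as possible, flow for time $L$ and mark the first vector from there on that is based in $H_0$. Telescoping gives
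$$\rho(\gamma)=\tilde f_0\,A_1\cdots A_s\,A'.$$
Here $f_0$ is based at $o$, the factor $A'$ lies in a compact set, and there is one factor $A$ for each pair of consecutive marked vectors $f,f'$.

We claim that for small $\eta$ every such factor is within $2\theta$ of $\langle\infty,0\rangle$. It is enough to check this along sequences with $\eta\to0$. Below, $a$ and $a'$ range over a finite subset of $\Delta$ that depends only on $L$.

Suppose first that $f'=f\phi_t$ lies on the same geodesic as $f$. Then $A=\iota(\omega)^{-1}\rho(b)\iota(\omega')$, where $b\in\Delta$ and $\omega^{-1}b\omega'=\phi_t$. If $t$ stays bounded, then $b$ takes finitely many values and $A$ is asymptotic to $\iota(\phi_t)$. If $t\to\infty$, the segment stays in one horoball after time $L$, so $b=a^{-1}\gamma_k^Ja'$ with $|J|\to\infty$. By (\ref{eta}), $e^{JX_k}$ and $e^{JN}$ both tend to $\Pi$. So $A$ is again asymptotic to $\iota(\phi_t)$.

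Suppose next that $f$ is the last marked vector on one geodesic and $f'$ is the first on the next. Each is within $L$ of the horoball at the corresponding end of its geodesic. Hence
$$A=\iota(\omega)^{-1}\rho(a)^{-1}B_k\,e^{(J\pm ih)X_k}\,B_k^{-1}\rho(a')\iota(\omega'),$$
with $J\in\Z$ and $a\omega(\infty)=a'\omega'(0)=b_k(\infty)$. The middle term tends to $\Pi$, so $A\to\langle\infty,0\rangle$ by (\ref{equiv}). This proves the claim.

Now fix $\rho$ and scale the factors so that Lemma \ref{cone} applies. Up to bounded factors on either side, each $A_j$ is some $e^{JX_k}$, possibly with $J=0$, and it accounts for a subword of length $O(1+|J|)$. The eigenvalues of $X_k$ have distinct real parts, so $2\sigma_2(A_j)\leq\min(1/5,Ce^{-\mu|J|})$ for some $C,\mu>0$. By Lemma \ref{cone}, $(\sigma_2/\sigma_1)(\rho(\gamma))$ decays exponentially in $|\gamma|$. Thus $\rho$ is Anosov.

Let $x$ lie in the open arc behind a wall of the base piece, and let $\gamma\to x$. Eventually $f_0$ is the vector from $o$ towards $q(x)$. By Lemma \ref{cone}, any rank one limit of $[A_1\cdots A_s]$ has image within $O(\theta)$ of $[e_1]$. So by Theorem \ref{anosov}, $p(x)$ is within $O(\theta)+o(1)$ of $\iota(f_0)[e_1]=[p_{q(x)}]$. The inverse factors are close to $[e_3e_3^t]$, and the same argument for row vectors controls $\ell(x)$. Such points $x$ are dense and $\theta$ is arbitrary, so we have the first estimate. The second follows by exchanging $\Sigma_1$ and $\Sigma_2$.
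\done{proof of Lemma \ref{glue}}

The next lemma computes a class in $\cE(\rho)$ from the models.

\begin{lemma}\label{compute}
There is an $\eta_0>0$, independent of $h$, with the following property. Suppose that $\eta<\eta_0$ and that each $(\alpha_k,\beta_k,h)$ is admissible, with wrapping number $1$ and degree $d_k$. Then $\rho$ is Anosov, $\cE(\rho)$ is defined, and it contains $\sum_k\pm d_k[c_k]$ for some choice of signs.
\end{lemma}

\proof
{\em Comparison with the model.} Fix $k$ and drop it from the notation. Choose homeomorphisms $t:I_j\to\R$ with $t(\gamma x)=t(x)+1$, independent of $\rho$ and $h$. Then $t-q_j$ is bounded. Setting $z=t$ on $I_1$ and $z=t+ih$ on $I_2$ identifies $\partial\Gamma$ with $\mathbb S$. On $I_1\cup I_2$ write
$$B^{-1}\xi(x)=e^{z(x)X}\chi(x).$$
The flag $\chi(x)$ is $\gamma$-invariant. The flags transverse to $\nu(\infty)$ are those of the form $p=(a,b,1)^t$, $\ell=(1,c,-a-bc)$. They form a copy of $\C^3$ with origin $\nu(0)$. By Lemma \ref{glue}, applied on fundamental intervals for $\gamma$, the map $\chi$ takes values in a fixed closed ball $Q$ about this origin when $\eta$ is small.

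With this normalization $\ell N^2p'=1$ for any two flags $(p,\ell),(p',\ell')$ in $Q$. By (\ref{eta}), if $R$ is a large constant and $\eta$ is small, then for all such flags
\begin{equation}\label{compare}
\left|\frac{\ell\,e^{\tau X}p'}{F(\tau)}-1\right|\leq\frac1{100}\qquad\mbox{if }\im\tau=\pm h,\ \mbox{ or if }\tau\in\R\mbox{ and }|\tau|\geq R .
\end{equation}
Contracting $\chi$ linearly to the origin gives a $\gamma$-equivariant homotopy from $B^{-1}\xi$ to $\zeta$. It is continuous at $\gamma^\pm$, because the projective limits of $e^{\tau X}$ as $\re\tau\to\pm\infty$ are near $[N^2]$ and so annihilate no vector from $Q$.

Call a triple {\em thin} for this wall if any two of its points that lie on the same line are at distance at least $R$. Modulo $\gamma$, the positive thin triples form a compact set. By (\ref{compare}) and its limiting case at $\pm\infty$, a thin triple stays pairwise transverse during the homotopy, and $\log T$ stays within $1/10$ of its value for $\zeta$.

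The constant $K$ of Lemma \ref{wrap} is $o(1)$. Indeed, $\vartheta\to1$ on bounded sets as $X\to N$. Far out on $\R$, and on $\R\pm ih$, the matrix $e^{\tau X}$ is near $\Pi$, so the ratio $F'/F$ of its $(2,3)$ and $(1,3)$ entries is small. By Lemma \ref{wrap} and (\ref{collinear}), all collinear triples of $\zeta$ therefore lie in the interior of the thin set. Moreover, at a triple in the frontier of the thin set, and throughout the homotopy,
\begin{equation}\label{frontier}
|\log T|<1/5\quad\mbox{ or }\quad|\log T-2\pi i|<1/5,
\end{equation}
according as the pair at distance $R$ lies in $I_1$ or in $I_2$.

\medskip\noindent{\em Decomposing the space of triples.}
Define thin triples for all other walls by $\Gamma$-equivariance. Say that a piece $P$ {\em sees} a triple if $q_P$ is injective on it. At most one piece sees a given triple. For if a wall separates two pieces, then one of its closed sides contains two of the points, and that side is collapsed by the piece opposite to it.

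If some wall has at most one point of the triple in each open side, then no piece sees the triple. Such a wall is unique, since distinct walls have no common endpoint, and the triple is thin for it. Otherwise, direct each wall towards the open side that contains two of the points. Nested sides shrink to a point, so following these directions leads to a piece $P$ all of whose walls point inward. This piece sees the triple.

Suppose that such a triple is thin for some wall. Since $t-q_j$ is bounded and $R$ is large, the piece adjacent to that wall on the side of the majority sees the triple, and so is $P$. The center of the ideal triangle spanned by the $q_P$-images then lies deep in the horoball of that wall. Conversely, if the center lies deep enough in a horoball, then the triple is thin for the corresponding wall.

It follows that a triple is thin for at most one wall. So the thin sets descend to disjoint compact sets $Y_1,\dots,Y_r\subset Y$. It also follows that a triple which is thin for no wall is seen by a piece $P$, and that its $q_P$-image lies, modulo the group of $P$, in a fixed compact set of distinct triples. By Lemma \ref{glue}, $T=1+o(1)$ at such a triple. In particular $\delta\neq0$ there.

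\medskip\noindent{\em Conclusion.}
Off the $Y_k$, take the value of $\log T$ near $0$ if $P$ covers $\Sigma_1$, and the value near $2\pi i$ if $P$ covers $\Sigma_2$. This is continuous, because being seen by $P$ is an open condition. On $Y_k$ take the branch that the homotopy carries over from the model. By (\ref{frontier}) the choices agree along the frontier, so $T$ has a logarithm on $Y$.

The set $Z$ lies in the union of the $Y_k$, and the homotopy creates no zeros on their frontiers. So the contribution of $Y_k$ can be computed with $\zeta$, using a perturbation that is invariant under translation. Each zero in $D$ then gives one closed orbit of the translation flow, whose projection to $S$ is freely homotopic to $c_k$. The contribution is $\pm d_k[c_k]$.
\done{proof of Lemma \ref{compute}}

It remains to check that the room needed for a wrap does not depend on $n$.

\begin{lemma}\label{room}
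There is an absolute constant $C$ with the following property. Let $\alpha$ and $\beta(s)$, $0\leq s\leq s_0$, have positive real parts, with $\beta(s)$ continuous, and let $F_s$ be the corresponding function. Suppose that $F_0$ has at most one nonzero real zero. If there is one, suppose that it is simple and continues to a zero $t_*(s)$ of $F_s$ with $\im t_*(s)=s/2$. Fix $h\geq1$ and let $X=X(\epsilon\alpha,\epsilon\beta(\epsilon h))$. Then as $\epsilon\to0$, the upper limits of the two suprema in (\ref{eta}) for $X$ are at most $C/h$.
\end{lemma}

\proof
Since $e_3$ is a cyclic vector for $X$, the matrix $e^{zX}$ is an injective linear function of its third column $(F,F',F'')^t$. As $X\to N$ this function tends to $FN^2+F'N+F''I$. Put $\tau=\epsilon z$ and $s=\epsilon h$. By rescaling, the third column is proportional to
$$\big(F_s(\tau):\epsilon F_s'(\tau):\epsilon^2F_s''(\tau)\big).$$
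Take any sequence with $\epsilon\to0$ and $\im z\in\{0,\pm h\}$. This set of $z$ is symmetric, so inverses are covered as well. Pass to a subsequence on which $\tau$ converges in $[-\infty,\infty]$.

If $\tau\to0$, the column is asymptotic to $(z^2/2:z:1)$, so $[e^{zX}]$ is asymptotic to $[e^{zN}]$. When $\im z=\pm h$ this is within $C/h$ of $[N^2]$.

In the remaining cases $[e^{zN}]\to[N^2]$. If $\tau$ tends to $\pm\infty$ or to a point where $F_0\neq0$, then $F_s'/F_s$ and $F_s''/F_s$ stay bounded, and $[e^{zX}]\to[N^2]$. If $\tau\to t_*(0)$, the column is asymptotic to $(z-t_*(s)/\epsilon:1:0)$. Since $\im t_*(s)/\epsilon=h/2$, the first entry has modulus at least $h/2$. So every limit of $[e^{zX}]$ is within $C/h$ of $[N^2]$.
\done{proof of Lemma \ref{room}}

We can now assemble the main result.

\begin{theorem}\label{main}
There is a representation $\rho_\infty$ in the boundary of quasi-Hitchin space that lies in the closures of infinitely many distinct components of $\cA(S)$. It is the composition of $\iota$ with a representation in the boundary of quasifuchsian space.
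\end{theorem}

\proof
Fix any $h\geq1$ with $C/h<\eta_0$, and let $\rho_\infty=\iota\circ\bar\rho_\infty$ be as above. It is not Anosov, since $\rho_\infty(\gamma_1)$ is unipotent.

First take every $X_k$ to be $X(\epsilon,\epsilon)$. Lemma \ref{room} applies, with $F_s(t)=\cosh t-1$. Lemmas \ref{deform} and \ref{glue} then give Anosov representations in $\iota(PSL_2(\C))$ that converge to $\rho_\infty$. So $\bar\rho_\infty$ is in the boundary of quasifuchsian space, and $\rho_\infty$ is in the boundary of quasi-Hitchin space.

For each $n$, fix $m$ large enough for Lemmas \ref{zeros} and \ref{degree}, and let $\beta_n(s)=2\pi i/(-m+iy(s))$. With $\alpha=1/(1+i)$, put
$$X_1=X(\epsilon\alpha,\epsilon\beta_n(\epsilon h)),\qquad X_2=\cdots=X_r=X(\epsilon\alpha,\epsilon\beta_1(\epsilon h)).$$
Lemma \ref{deform} gives a path of representations $\rho_{n,\epsilon}$ that converges to $\rho_\infty$ as $\epsilon\to0$. By Lemma \ref{room}, $\eta<\eta_0$ for all small $\epsilon>0$. So the end of this path lies in a single component $\mathcal B_n$ of $\cA(S)$, and $\rho_\infty\in\overline{\mathcal B_n}$.

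By (\ref{scale}) and Lemmas \ref{zeros}, \ref{degree} and \ref{compute}, the set $\cE$ of $\mathcal B_n$ contains a class $\sum\pm d_k[c_k]$ with $|d_1|\geq3(n-1)-48$ and $|d_k|\leq48$ for $k\geq2$. Since $c_1$ is nonseparating, these classes are unbounded in $H_1(S;\Z)$. By Lemma \ref{invariant} each component accounts for only finitely many classes. Hence infinitely many of the $\mathcal B_n$ are distinct.
\done{proof of Theorem \ref{main}}

\begin{cor}\label{finite}
The components of $\cA(S)$ do not form a locally finite family, either in $Hom(\Gamma,G)$ or in its quotient by conjugation.
\end{cor}

\proof
Every neighborhood of $\rho_\infty$ meets every $\mathcal B_n$. Since $G$ is connected, each component is invariant under conjugation, so distinct components stay distinct in the quotient.
\done{proof of Corollary \ref{finite}}

Theorem \ref{main} uses wraps that do not exist in $PSL_2(\C)$. We finish by showing that the Kleinian wraps of \cite{Mc,BH} cannot be undone by a small deformation in higher rank. Let $\iota_d:PSL_2(\C)\to PSL_d(\C)$ be the irreducible representation. Let $QH_d$ be the component of the Borel Anosov representations that contains the images under $\iota_d$ of the quasifuchsian ones.

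\begin{theorem}\label{self}
Let $h$ be large and $d\geq3$. Then $\iota_d\circ\bar\rho_\infty$ is in the closure of $QH_d$, and each of its sufficiently small neighborhoods meets $QH_d$ in a disconnected set.
\end{theorem}

\proof
We use two families from the second part of Lemma \ref{deform}. The first has $\beta=\epsilon\to0$, as above. The second has $\beta=2\pi i/\Omega$, where $\Omega=-m+2ih/3$ and $m\to\infty$. In both, $F(z)=2\beta^{-2}\sinh^2(\beta z/2)$.

For the second family $e^{\Omega X}=I$. Let $\im z\in\{0,\pm h\}$. If $z=j\Omega+z'$ with $z'$ bounded, then $e^{zX}$ is asymptotic to $e^{z'N}$, and $|z'|\geq h/3$ unless $j=0$ and $z$ is real. If $\dist(z,\Omega\Z)\to\infty$, then $F'/F$ and $F''/F$ tend to $0$, so $e^{zX}\to\Pi$. Thus $\limsup\eta=O(1/h)$. By Lemma \ref{glue}, both families come from quasifuchsian representations converging to $\bar\rho_\infty$.

Consider the wall of $\gamma=\gamma_1$. Let $x\in I_1$ and $x'\in I_2$ be attracting fixed points of nonperipheral elements in the groups of the two adjacent pieces. For $\rho\in QH_d$, let $E$ be the spectral projection of $\rho(\gamma)$ onto its attracting line, and set
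$$\Psi=\frac{\ell(x')p(x)}{\ell(x')\,E\,p(x)}.$$
As $x$ slides along $I_1$ to $\gamma^+$, this number stays in $\C^*$ by transversality, and it tends to $1$. That defines a logarithm $\log\Psi$ which is continuous on $QH_d$.

Near $\iota_d\circ\bar\rho_\infty$ write $\rho(\gamma)=e^M$, with $M$ traceless and near a regular nilpotent $M_\infty$. Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $M$, in order of decreasing real part. The function
$$W=\log\Psi-\sum_{j>1}\Log(\lambda_1-\lambda_j)$$
is continuous on this part of $QH_d$. Since $E=\prod_{j>1}(M-\lambda_j)/(\lambda_1-\lambda_j)$, we have
$$e^W\longrightarrow\frac{\ell(x')p(x)}{\ell(x')\,M_\infty^{d-1}\,p(x)}\qquad\mbox{as }\rho\to\iota_d\circ\bar\rho_\infty .$$
The flags on the right are Veronese flags at two distinct points, neither of them fixed by $\bar\rho_\infty(\gamma)$. So the limit is finite and nonzero. If $\mathcal V$ is a small neighborhood of $\iota_d\circ\bar\rho_\infty$, it follows that $W$ varies by less than $1$ on any connected subset of $\mathcal V\cap QH_d$.

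We evaluate $W$ on our two families. There $\lambda_1-\lambda_j=(j-1)\beta$, and along all of $I_1$ the function $\Psi$ is the $(d-1)$-st power of a cross ratio in $\C P^1$. For $d=3$, (\ref{compare}) and its limiting case show that $\log\Psi$ is within $1/10$ of $2\log(1-e^{-\beta\tau})$. Here $\tau=z(x)-z(x')$, and the branch is the one on $\R-ih$ that vanishes at $+\infty$. So for every $d$,
$$\frac{W+\log\,(d-1)!}{d-1}\quad\mbox{is within $1/20$ of}\quad\log(1-e^{-\beta\tau})-\Log\beta .$$

Suppose we instead continue the logarithm from $+\infty$ along the positive real axis to $1$, and then along a straight segment to $\tau$. On the positive axis this is the principal branch, so the right side has the same limit for both families. By the argument principle, the two continuations differ by $\pm2\pi i$ times the number of zeros of $1-e^{-\beta z}$ between the two paths. For the first family there are none. For the second there is exactly one, at $-\Omega$. Hence the two families eventually lie in different components of $\mathcal V\cap QH_d$.
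\done{proof of Theorem \ref{self}}

For $d=2$, Bromberg \cite{Br} (for the punctured torus) and Magid \cite{Ma} (for closed surfaces) went on from self-bumping to the failure of local connectivity. Our invariants separate Anosov representations but do not separate their limits, so we leave the corresponding statement open.

\begin{conjecture}
For every $d\geq3$ the closure of $QH_d$ is not locally connected.
\end{conjecture}

\end{document}
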